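# Selling Many Goods Through Mass Transfers

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study a monopolist who sells any number of goods to a buyer with additive and independent values. We show that (i) global incentive constraints can be ignored whenever every value distribution has a concave virtual value and a non-decreasing, convex density elasticity, and (ii) for exponential values with arbitrary means, the unique optimal mechanism sells a single chain of lotteries, at prices given by a greedy recursion. The exponential problem was previously solved only for two goods or for equal means.

## 1. Introduction

A seller of one good can usually ignore global incentive constraints. She solves a relaxed problem that keeps only the envelope condition, and the regularity condition of Myerson (1981) makes its solution incentive compatible.

With several goods, the neglected constraint is that the buyer's indirect utility be convex, and it may bind for well-behaved distributions. Conditions under which it is slack are known for two goods. For more goods with independent values, slackness has, to our knowledge, been established only in isolated symmetric cases, by guessing the optimum. The optimal mechanism is unknown even for three goods with general exponential values.

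This paper addresses both gaps. Theorem 1 gives two conditions on each marginal distribution under which the relaxation is exact, *for any number of heterogeneous goods*. They hold for uniform distributions starting at zero, for half-normal distributions, and for beta, gamma and Weibull distributions with shape parameters at least one.

Theorem 2 solves the exponential case. The seller offers only *saturated* lotteries, which deliver the same expected value from every good, except for goods already awarded with probability one. A continuum of such lotteries can be necessary with three goods.

The approach resembles that of Augias, Ghersengorin and Barreto (2024), who study redistributive market segmentation. They pair a cone of functions with a dual cone of elementary mass transfers, examine one kind of transfer at a time, and pass to arbitrary combinations by a local-to-global argument. Their version of that last step uses the linear independence of the elementary transfers, which fails here. Our argument rests on an invariance: *the optimal use of transfers along one coordinate preserves convexity in all coordinates*.

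**Related Literature.** The formulation in terms of indirect utility is due to Rochet (1987). McAfee and McMillan (1988), Manelli and Vincent (2006) and Pavlov (2011) study the multiple-good monopolist, with the sharpest results for two goods. Rochet and Choné (1998) show how convexity binds in multidimensional screening. Armstrong (1996) and Haghpanah and Hartline (2021) obtain solutions under conditions on the joint distribution that reduce the problem to one-dimensional paths.

Daskalakis, Deckelbaum and Tzamos (2013) relate the relaxed problem to optimal transport and solve the case of two exponential goods. Their 2017 paper proves strong duality for the unrelaxed problem. Giannakopoulos and Koutsoupias (2018a) solve the case of up to six i.i.d. uniform goods, and their slice-by-slice choice of prices is a precursor of our recursion. Giannakopoulos and Koutsoupias (2018b) give conditions for two goods and show that the relaxation is not always exact. Giannakopoulos (2015) proves that pure bundling is optimal for i.i.d. exponential goods, and bounds the optimal revenue when the means differ.

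Two technical ideas come from elsewhere. Lemma 2 is a standard consequence of the approximation scheme of Browder (1967). The last step in the proof of Proposition 2 follows the strategy used by Alter, Caselles and Chambolle (2005) for convex calibrable sets.

## 2. Model

**Primitives.** A seller has $m$ goods and no costs. A risk-neutral buyer has additive values $x_1,\dots,x_m$, drawn independently. The value $x_j$ has distribution $F_j$, with a positive $C^1$ density $f_j$ on $(0,b_j)$, where $b_j\le\infty$. Let $X=\prod_j(0,b_j)$, and let $e_j$ be the $j$-th unit vector.

**Mechanisms.** A mechanism is a menu of lotteries $a\in[0,1]^m$ with prices, and the buyer may opt out. Let $\mathcal U$ be the set of functions $u:X\to\mathbb R_+$ with
$$0\le u(x+se_j)-u(x)\le s\qquad\text{for all } j \text{ and } s\ge0 .$$
The indirect utilities of mechanisms are the convex members of $\mathcal U$, and type $x$ receives the lottery $\nabla u(x)$ almost everywhere (Rochet, 1987). Revenue is
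$$R(u)=\mathbb E[x\cdot\nabla u(x)-u(x)].$$
The *seller's problem* maximizes $R$ over convex $u\in\mathcal U$. The *relaxed problem* maximizes it over all of $\mathcal U$.

**Definition 1 (Double regularity).** A distribution $F$ is *doubly regular* if

(a) its virtual value $x-I(x)$ is concave, where $I=(1-F)/f$;

(b) its density elasticity $\xi(x)=-xf'(x)/f(x)$ is non-decreasing and convex.

Such a distribution has finite moments. Indeed, on an unbounded support $\xi$ cannot be constant, so it grows at least linearly and $f$ has an exponentially decaying tail.

**Example 1.** The following distributions and their rescalings are doubly regular for $\alpha,\beta\ge1$.

| Family | $I(x)$ | $\xi(x)$ |
|---|---|---|
| Gamma | $\int_0^\infty(1+y/x)^{\alpha-1}e^{-y}dy$ | $x-\alpha+1$ |
| Weibull | $x^{1-\alpha}/\alpha$ | $\alpha x^\alpha-\alpha+1$ |
| Half-normal | $\int_0^\infty e^{-xy-y^2/2}dy$ | $x^2$ |
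| Beta | $(1-x)\int_0^1(1-y+y/x)^{\alpha-1}(1-y)^{\beta-1}dy$ | $(\beta-1)\frac{x}{1-x}-\alpha+1$ |

Each integrand is log-convex in $x$. In the last row, $I$ is a product of two non-negative, non-increasing convex functions, hence convex.

## 3. An Illustrative Example

Take three exponential goods with means $1$, $1$ and $6$, and let $z=(x_1,x_2,x_3/6)$. Integration by parts gives
$$R(u)=\mathbb E[u\cdot(z_1+z_2+z_3-4)].$$
The seller wants utility to be low where the weight is negative and high where it is positive. The slope constraints limit her, and their multipliers can be read as transfers of weight along the axes.

Fix a small $z_3$ and allow transfers only along the first two axes. These two goods are then bundled at the effective price $p(z_3)$ at which their buyers have zero total weight:
$$\mathbb E[z_1+z_2\mid z_1+z_2\ge p]=p+1+\frac1{p+1}=4-z_3 .$$
This calculation ignores incentives across values of $z_3$. Yet $p(z_3)$ is concave, so $z_1+z_2-p(z_3)$ is convex. Theorem 1 shows that this is a general phenomenon.

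This utility is generated by the lotteries $(1,1,t/6)$ at prices
$$P(t)=4t-1-2\sqrt{t(t-1)},\qquad 1\le t\le 6. \tag{1}$$
By Theorem 2, these lotteries and a suitably priced grand bundle form the optimal menu. Section 4.4 gives the verification.

## 4. Optimal Mechanisms

### 4.1 Ironing Preserves Convexity

A set is an *up-set* if it is closed under increasing the values. *Down-sets* are defined symmetrically.

Let $\Omega\subseteq X\times\mathbb R^d$, $d\ge0$, be an open convex up-set, bounded in the last $d$ coordinates, which serve as parameters. Let $\nu$ be the product of the value distribution and Lebesgue measure, restricted to $\Omega$. In $L^2(\nu)$, let $\Pi_j$ be the projection onto the functions that are non-increasing in $x_j$. Let $\Pi$ be the projection onto those that are non-increasing in every $x_j$.

We call $\Pi g$ the *ironing* of $g$. In dual terms, $\Pi_j$ evens out $g$ by downward transfers of mass along axis $j$, while $\Pi$ may combine transfers along all axes.

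Write a point as $(y,w)$ with $y=x_j$, and the section of $\Omega$ at $w$ as $(a(w),b_j)$. Let $\bar g(s,w)=\mathbb E[g(x_j,w)\mid x_j>s]$.

**Lemma 1 (One kind of transfer).** *If $F_j$ has a concave virtual value and $g\in L^2(\nu)$ is convex, then*
$$\Pi_jg(y,w)=\max\Big\{\inf_{a(w)<y'\le y}g(y',w),\ \inf_{a(w)\le s<b_j}\bar g(s,w)\Big\}, \tag{2}$$
*and this function is jointly convex. On almost every section, it equals $g$ up to some point and is constant afterwards.*

The proof is in Appendix A.

**Lemma 2 (Combining transfers).** *Let $C_1,\dots,C_n,K$ be closed convex subsets of a Hilbert space, with $C=\bigcap_iC_i\neq\emptyset$. If the projection onto each $C_i$ maps $K$ into $K$, so does the projection onto $C$.*

*Proof.* Fix $g\in K$, and let $h$ be its projection onto $C$. For $\delta>0$, let $u_\delta$ minimize $\delta\|u-g\|^2+\sum_i\operatorname{dist}(u,C_i)^2$. The first-order condition says that $u_\delta$ is the fixed point of the contraction
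$$u\mapsto\frac{\delta g+\sum_i\operatorname{proj}_{C_i}u}{\delta+n},$$
which preserves $K$. Hence $u_\delta\in K$.

Comparison with $h$ gives $\|u_\delta-g\|\le\|h-g\|$ and $\operatorname{dist}(u_\delta,C_i)^2\le\delta\|h-g\|^2$. Any weak limit point as $\delta\to0$ therefore lies in $C\cap K$ and is no farther from $g$ than $h$ is. It must equal $h$. ∎

The convex functions form a closed set in $L^2(\nu)$, because convex functions that converge almost everywhere converge locally uniformly. We always use their continuous versions.

**Proposition 1.** *If all virtual values are concave and $g\in L^2(\nu)$ is convex, then $h=\Pi g$ is convex. Moreover, for all up-sets $A$ and down-sets $D$ of $\Omega$,*
$$\int_Ag\,d\nu\ge\int_Ah\,d\nu,\qquad\int_Dg\,d\nu\le\int_Dh\,d\nu, \tag{3}$$
*with equality for $A=\{h\le\lambda\}$ and $D=\{h>\lambda\}$.*

*Proof.* Convexity follows from Lemmas 1 and 2. The rest is the usual first-order condition. For small $\varepsilon>0$, the functions $h-\varepsilon\mathbf 1_A$, $h+\varepsilon\mathbf 1_D$ and $h\pm\varepsilon\chi(h)$ are non-increasing, where $\chi$ is any bounded Lipschitz function. The first two give (3). Letting $\chi$ approach an indicator gives the equalities. ∎

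### 4.2 Exactness of the Relaxation

**Theorem 1 (Global incentive constraints are slack).** *If $F_1,\dots,F_m$ are doubly regular, then the relaxed problem has a convex solution. Hence a mechanism is optimal if and only if its indirect utility solves the relaxed problem.*

#### Intuitive Explanation of Theorem 1

Condition (b) makes revenue a weighted integral of $u$ with a convex, non-decreasing weight. The relaxed problem is nearly solved by projecting a large multiple of that weight onto the constraints. Condition (a) ensures that the projection remains convex.

#### Proof of Theorem 1

The next lemma, proved in Appendix B, takes care of boundary terms and unbounded elasticities.

**Lemma 3.** *For every $\varepsilon>0$ there is a Lipschitz, convex, non-decreasing $g$ such that $|R(u)-\mathbb E[ug]|\le\varepsilon$ for all $u\in\mathcal U$.*

Take $\Omega=X$. Let $C_0=\{u\ge0\}$, let $C_j$ consist of the $u$ for which $u-x_j$ is non-increasing in $x_j$, and let $C=\bigcap_{j=0}^mC_j$. Let $K$ be the cone of convex non-decreasing functions. Then $\mathcal U\subseteq C$, and $C\cap K$ is the set of convex members of $\mathcal U$.

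The projection onto $C_0$ is $u\mapsto u^+$, which preserves $K$. The projection onto $C_j$ is $u\mapsto x_j+\Pi_j(u-x_j)$. For $u\in K$, it is convex by Lemma 1. Along axis $j$, it follows $u$ and then has slope one. In the other coordinates, it is non-decreasing by (2). So it also preserves $K$.

Let $g$ be as in Lemma 3, and let $u_\lambda$ be the projection of $\lambda g$ onto $C$, for $\lambda>0$. Lemma 2 gives $u_\lambda\in C\cap K$. For any $u\in\mathcal U$, expanding $\|u_\lambda-\lambda g\|^2\le\|u-\lambda g\|^2$ yields
$$R(u_\lambda)\ge R(u)-2\varepsilon-\frac{\|u\|^2}{2\lambda}.$$
Letting $\lambda\to\infty$ and then $\varepsilon\to0$ shows that the two problems have the same value.

Finally, take a maximizing sequence of convex functions, normalized to vanish at the origin. A subsequence converges locally uniformly, and its gradients converge almost everywhere. By dominated convergence, the limit is optimal. ∎

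### 4.3 Exponential Values

Now let the values be exponential with means $\theta_1\le\dots\le\theta_m$. We use the standard exponential coordinates $z_j=x_j/\theta_j$.

**Definition 2 (Saturation).** A lottery $a$ is *saturated* if $\theta_ia_i<\theta_ja_j$ implies $a_i=1$.

In a saturated lottery, expected value cannot be shifted from a good that delivers more of it to a good that delivers less. These lotteries form a chain, $a^t_j=\min\{1,t/\theta_j\}$ for $t\in[0,\theta_m]$.

To price them, consider the first $k$ goods alone. For $z\in\mathbb R^k_+$, write $|z|=\sum_{j\le k}z_j$ and $\theta\cdot z=\sum_{j\le k}\theta_jz_j$. Define
$$\mu_M(A)=\int_A(|z|-M)e^{-|z|}dz,\qquad H_k(p)=\{z\in\mathbb R^k_+:\theta\cdot z\ge p\},$$
$$\eta_k(p)=\inf\big\{\mathbb E[\,|z|\mid A\,]:A\subseteq H_k(p)\text{ is a non-null up-set}\big\},$$
$$\psi_k(t)=\inf_{p\in\mathbb R}\{t\,\eta_k(p)-p\},\qquad t\ge\theta_k .$$

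The following lemma is proved in Appendix C.

**Lemma 4.**

*(i) $\eta_k$ is convex and non-decreasing, with slopes at most $1/\theta_k$. It equals $k$ for $p\le0$, and $\eta_k(p)\ge p/\theta_k$.*

*(ii) $\psi_k$ is concave and continuous, with $0\le\psi_k(t)\le tk$ and $\psi_1(t)=t$.*

*(iii) $\eta_k(p)\le M$ if and only if $p\le tM-\psi_k(t)$ for all $t\ge\theta_k$.*

*(iv) $\psi_{k+1}(\theta_{k+1})\ge\psi_k(\theta_{k+1})$ for $k<m$.*

For $M>k$, let $p_k(M)>0$ be the unique solution of $\eta_k(p)=M$. For $l<m$, let
$$\pi_l(M)=\min_{\theta_l\le t\le\theta_{l+1}}\{tM-\psi_l(t)\}.$$
Given $k$, $p$ and $M$, define the following functions on $\mathbb R_+^k$:
$$V_0=0,\qquad V_l=\sum_{j\le l}\theta_jz_j-\pi_l\Big(M-\sum_{l<j\le k}z_j\Big)\quad(1\le l<k),\qquad V_k=\theta\cdot z-p .$$
Finally, let
$$G_k(p,M)=\{z\in\mathbb R^k_+: V_k\ge V_l\text{ for all }l<k\}.$$
This set depends only on $p$, $M$, the means, and $\psi_1,\dots,\psi_{k-1}$.

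**Theorem 2 (Optimal menu).**

*(i) The following menu is optimal. For each $k<m$ and $t\in[\theta_k,\theta_{k+1}]$, offer the lottery $a^t$ at the price $(m+1)t-\psi_k(t)$. Offer the grand bundle at the price $p_m(m+1)$.*

*(ii) Every optimal mechanism has the same indirect utility as this menu.*

*(iii) The prices are determined greedily, for $k=1,\dots,m$ in turn, by*
$$p_k(M)=\sup\{p:\mu_M(G_k(p,M))<0\},\qquad\psi_k(t)=\inf_{M>k}\{tM-p_k(M)\}.$$

#### Intuitive Explanation of Theorem 2

The weight in the revenue formula depends only on $|z|$. Consider the buyers who receive the first $k$ goods with certainty. The remaining goods affect their weight only through the number $M=m+1-\sum_{j>k}z_j$. The seller sets the effective price of the first $k$ goods so that these buyers have zero total weight. That price is $p_k(M)$. It is concave in $M$, and its slope $t$ pins down the probabilities of the remaining goods.

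#### Proof of Theorem 2

For $1\le l<k$, split $z=(\zeta,y)$ with $\zeta\in\mathbb R^l_+$, and put
$$M'=M-|y|,\qquad p'=p-\sum_{j>l}\theta_jz_j .$$
The differences among $V_l,\dots,V_k$ depend only on $y$. The functions $V_i$ with $i<l$ are those of the $l$-good problem with parameter $M'$. Hence:

(S) *Every non-empty section of $G_k(p,M)$ at $y$ equals $G_l(p',M')$.*

Call $(p,M)$ *$k$-critical* if $\eta_k(p)=M<\eta_k(p+\varepsilon)$ for all $\varepsilon>0$. This forces $p\ge0$. The next lemma is also proved in Appendix C.

**Lemma 5.** *Let $\eta_k(p)\le M$ and $z\in\mathbb R_+^k$.*

*(i) $V_1\ge\theta_1(|z|-M+1)$.*

*(ii) Let $1\le l<k$. Suppose that $V_l>V_{l+1}$ at $z$, or that $l=k-1$, $V_l=V_k$ at $z$, and $\eta_k(p)<M$. Then the minimum defining $\pi_l(M')$ is attained at some $t<\theta_{l+1}$, and $(\pi_l(M'),M')$ is $l$-critical.*

The main step shows that a single inequality controls all down-sets at once. It is proved in Appendix D.

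**Proposition 2 (Local to global).** *Let $\eta_k(p)\le M$ and $G=G_k(p,M)$. Then $\mu_M(D)\le0$ for every down-set $D$ of $G$. If $\eta_k(p)<M$, then $\mu_M(G)<0$.*

The set $G$ is an up-set in $H_k(p)$, so $\mu_M(G)\ge0$ whenever $\eta_k(p)\ge M$. Together with Proposition 2, this gives the first formula in (iii). The second restates the definition of $\psi_k$: prices with $\eta_k(p)=k$ are covered by letting $M\downarrow k$.

At a critical pair we thus have $\mu_M(G)=0$. Integrating over level sets gives
$$\int_Gv\,d\mu_M\le0\quad\text{for every non-increasing Lipschitz } v. \tag{4}$$

*Optimality.* Set $k=m$, $M=m+1$ and $p=p_m(m+1)$. The indirect utility of the menu is $u^*=\max_{0\le l\le m}V_l$. Integration by parts gives $R(u)=\int u\,d\mu_{m+1}$ for $u\in\mathcal U$.

Let $E_l$ be the set on which $l$ is the largest maximizing index. For $1\le l<m$, each non-empty section of $E_l$ at $y$ is $G_l(\pi_l(M'),M')$, and this pair is critical by Lemma 5(ii). Likewise $E_m=G_m(p,M)$, and $(p,M)$ is critical.

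Take $u\in\mathcal U$ and put $v=u-u^*$. On each of these sections $u^*$ has the largest allowed slopes, so $v$ is non-increasing and (4) applies. On $E_0$ we have $v\ge0$, and $|z|<m$ by Lemma 5(i). Summing over the regions gives $R(u)\le R(u^*)$, which proves (i).

*Uniqueness.* Suppose $R(u)=R(u^*)$. Then $v=0$ on the relatively open set $E_0$. All prices are positive, so $0\in E_0$. Convexity of the $V_l$ then shows that $\{u^*=0\}$ is the closure of $E_0$, and $v$ vanishes there too.

Let $l\ge1$, and write a section of $E_l$ as $G_l(p',M')$. On almost every section, equality in (4) gives $\mu_{M'}(\{v<-\varepsilon\})=0$ for almost every $\varepsilon>0$. Since $u\ge0$, this up-set lies in $H_l(p'+\varepsilon)$. Criticality forces it to be null. By continuity, $v\ge0$ everywhere.

We show $v\le0$ on $E_l$ by induction on $l$. Given $\zeta$ in a section, let $s\ge0$ be minimal with $s\zeta$ in that section. Then $v(\zeta,y)\le v(s\zeta,y)$. If $s>0$, the point $(s\zeta,y)$ is a limit of points in regions of lower index, so $v\le0$ there. If $s=0$, then $u^*(0,y)=-p'\le0$, so $v(0,y)=0$. This proves (ii). ∎

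### 4.4 Discussion

**Known cases.** For $m=2$, the lotteries cost $2t$. Utility is linear in $t$, and $t=\theta_2$ is dominated by the grand bundle. What remains is the lottery $(1,\theta_1/\theta_2)$ at price $2\theta_1$ and the grand bundle, as in Daskalakis, Deckelbaum and Tzamos (2013). With equal means, every lottery is the grand bundle, as in Giannakopoulos (2015).

**Infinite menus.** Return to Section 3. There, $G_2(p,M)=\{|z|\ge p\}$ if $p\le M-1$, and it is empty otherwise. Theorem 2(iii) gives $p_2+1+1/(p_2+1)=M$, and hence $\psi_2(t)=1+2\sqrt{t(t-1)}$. This yields (1).

The function $P$ is strictly convex, with an interior minimum of $1+\sqrt3$. Separate selling earns $8/e>1+\sqrt3$. No type pays more than the price of the grand bundle, so that price is at least $8/e$. Types with $z_1+z_2>3$ and small $z_3$ therefore buy the lottery that solves $P'(t)=z_3$. By Theorem 2(ii), every optimal mechanism sells uncountably many lotteries.

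**Erlang values.** A gamma value with integer shape is a sum of i.i.d. exponential values. Treating the summands as separate goods can only help the seller. The optimal menu awards them with equal probability, so it is feasible for the original goods. Theorem 2 thus also gives an optimal menu for arbitrary independent Erlang values.

## 5. Concluding Remarks

Double regularity is checked one good at a time. It is sufficient for the relaxation to be exact, and we do not claim that it is necessary.

For i.i.d. values uniform on $[0,1]$, Theorem 1 shows that convexity can be dropped for every $m$. Giannakopoulos and Koutsoupias (2018a) conjecture that a particular deterministic menu is optimal in that case. We do not settle that conjecture.

# Appendices

## A. Proof of Lemma 1

We drop the index $j$.

**Step 1: the formula.** Fix a section on which $g$ is square-integrable, and suppress $w$. If $g$ is non-increasing, both sides of (2) equal $g$.

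Otherwise $g$ is eventually increasing, and so is $\bar g$. Hence $\bar g$ attains its minimum $c$ at some $s^*\in[a,b)$. There are two cases.

- If $s^*>a$, the first-order condition gives $g(s^*)=c$. Also, $g$ is non-increasing on $(a,s^*]$, since otherwise $g>c$ after $s^*$.
- If $s^*=a$, the average of $g$ over each $(a,y]$ is at most $c$.

In both cases, the right side of (2) equals $g$ before $s^*$ and $c$ afterwards. The residual vanishes before $s^*$, has mean zero, and has non-negative upper-tail integrals. It is therefore orthogonal to this function and has a non-positive inner product with every non-increasing function. These properties characterize the projection.

**Step 2: averaging tails.** Let $Z$ be standard exponential. Define $\sigma_s(r)$ by
$$1-F(\sigma_s(r))=e^{-r}(1-F(s)).$$
Then $\sigma_s'=I(\sigma_s)$, and $\sigma_s(Z)$ has the law of $x$ conditional on $x>s$. The function $\tau(s)=\mathbb E[x\mid x>s]$ satisfies
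$$\tau'(s)=\frac{\tau(s)-s}{I(s)}=\int_0^\infty e^{-r}\exp\Big(\int_0^rI'(\sigma_s(q))\,dq\Big)dr .$$
Because $I$ is convex, $\tau$ is convex and strictly increasing.

Fix $s_0,s_1$ and $\alpha\in(0,1)$. Define $s$ by $\tau(s)=(1-\alpha)\tau(s_0)+\alpha\tau(s_1)$. Convexity gives $s\ge(1-\alpha)s_0+\alpha s_1$.

The tail mean $T_s(r)=\mathbb E[\sigma_s(Z)\mid Z>r]=\tau(\sigma_s(r))$ solves $T'=T-\tau^{-1}(T)$. Since $\tau^{-1}$ is concave, $\bar T=(1-\alpha)T_{s_0}+\alpha T_{s_1}$ satisfies
$$\bar T'\ge\bar T-\tau^{-1}(\bar T),\qquad\bar T(0)=T_s(0).$$
Wherever $T_s>\bar T$, we have $(T_s-\bar T)'\le T_s-\bar T$. Gronwall's inequality gives $T_s\le\bar T$.

Thus $\sigma_s(Z)$ and $(1-\alpha)\sigma_{s_0}(Z)+\alpha\sigma_{s_1}(Z)$ are increasing in $Z$ and have equal means, and the second has larger upper-tail means. This is the quantile criterion for the second to dominate in the convex order (Shaked and Shanthikumar, 2007, Section 3.A).

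**Step 3: convexity.** The first term in (2) is a partial minimum of a convex function over a convex set, so it is convex.

For the second, take $s_i\ge a(w_i)$ for $i=0,1$, and let $w=(1-\alpha)w_0+\alpha w_1$. Since $a$ is convex, the $s$ of Step 2 satisfies $s\ge a(w)$. The convex order and the joint convexity of $g$ give
$$\bar g(s,w)\le\mathbb E\,g\big((1-\alpha)\sigma_{s_0}(Z)+\alpha\sigma_{s_1}(Z),w\big)\le(1-\alpha)\bar g(s_0,w_0)+\alpha\bar g(s_1,w_1).$$
So the second term has a convex epigraph. The maximum in (2) is convex, never $-\infty$, and finite almost everywhere on the open set $\Omega$. It is therefore finite everywhere on $\Omega$. ∎

## B. Proof of Lemma 3

Fix a good and drop its index. Let $\kappa(x)=xf(x)$, so that $\kappa'=(1-\xi)f$.

Near zero $\xi$ is bounded, so $\kappa(0+)$ exists. It equals zero because $f$ is integrable. Since $\xi$ is bounded below and $\kappa\ge0$, the function $\xi f$ is integrable and $B=\kappa(b-)$ is finite. If $b=\infty$, then $B=0$ because $\kappa$ is integrable. Thus
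$$\kappa(x)=B+\int_x^b(\xi-1)f,\qquad\mathbb E[\xi]=1-B .$$
Integrating the first identity shows that $\mathbb E[x|\xi|]<\infty$.

Let $\xi_n\uparrow\xi$ be Lipschitz, convex and non-decreasing. If $b<\infty$, let $\rho_n$ be the multiple of $(x-b+1/n)^+$ with expectation one. Otherwise let $\rho_n=0$. The function
$$\gamma_n=\xi_n+B\rho_n-1+\mathbb E[\xi-\xi_n]$$
is Lipschitz, convex and non-decreasing, and has mean zero. With $\kappa_n(x)=\int_x^b\gamma_nf$,
$$\int_0^b|\kappa_n-\kappa|\le\mathbb E[x(\xi-\xi_n)]+\mathbb E[x]\,\mathbb E[\xi-\xi_n]+B/n\longrightarrow0 .$$

For $u$ with slope in $[0,1]$, we have $\mathbb E[xu']=\int u'\kappa$ and $\mathbb E[u\gamma_n]=\int u'\kappa_n$. These differ by at most $\int|\kappa_n-\kappa|$. Apply this along each axis, and take $g=\sum_j\gamma_{j,n}(x_j)-1$ with $n$ large. ∎

## C. Proofs of Lemmas 4 and 5

**Proof of Lemma 4.** (i) Increasing functions of independent variables are positively correlated (Harris, 1960). Hence $\eta_k\ge k$, with equality for $p\le0$. Monotonicity and the bound $\eta_k(p)\ge p/\theta_k$ are immediate. Translating an up-set by $se_k$ gives $\eta_k(p+\theta_ks)\le\eta_k(p)+s$, so $\eta_k$ is Lipschitz with the stated slopes.

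For convexity, let $J$ be a bounded open interval. Iron $g=|z|$ on
$$\Omega=\{(z,p):z>0,\ \theta\cdot z>p,\ p\in J\},$$
with $p$ as a parameter. The result $h$ is jointly convex by Proposition 1.

The constraints link only points with the same $p$. So for almost every $p$, the function $h(\cdot,p)$ is the ironing of $|z|$ on that slice. By (3) and its equality case, $\eta_k(p)=\inf_zh(z,p)$ for those $p$. The right side is convex in $p$, and $\eta_k$ is continuous. Hence $\eta_k$ is convex.

(ii) The bounds follow from (i). As a finite infimum of affine functions on a closed half-line, $\psi_k$ is concave and continuous. Since $\eta_1(p)=1+p^+/\theta_1$, we get $\psi_1(t)=t$.

(iii) Necessity follows from the definition of $\psi_k$. For sufficiency, take a subgradient $c\in[0,1/\theta_k]$ of $\eta_k$ at $p$.

If $c>0$, then $t=1/c$ satisfies $\psi_k(t)=t\eta_k(p)-p$, so $\eta_k(p)\le M$. If $c=0$, then $\eta_k(p)=k$. In that case use $\psi_k(t)\ge(t-\theta_k)k+\psi_k(\theta_k)$ and let $t\to\infty$ to obtain $M\ge k$.

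(iv) Let $t=\theta_{k+1}$, and let $A\subseteq H_{k+1}(p)$ be a non-null up-set. Its section at $z_{k+1}=s$ is an up-set in $H_k(p-ts)$. On every non-null section, therefore,
$$t\,\mathbb E[\,|z|\mid A,\ z_{k+1}=s\,]-p\ge\psi_k(t).$$
Average over $s$, and take infima over $A$ and $p$. ∎

**Proof of Lemma 5.** (i) For $k\ge2$, use $t=\theta_1$ in the definition of $\pi_1$. For $k=1$, use $p\le\theta_1(M-1)$.

(ii) Suppose $t=\theta_{l+1}$ attains the minimum. Writing $M''=M'+z_{l+1}$ and using Lemma 4(iv),
$$V_l\le\sum_{j\le l+1}\theta_jz_j-\big(\theta_{l+1}M''-\psi_{l+1}(\theta_{l+1})\big).$$
If $l+1<k$, the right side is at most $V_{l+1}$. If $l+1=k$, it is at most $V_k-\theta_k(M-\eta_k(p))$. Either bound contradicts the hypothesis.

So a minimizer satisfies $t<\theta_{l+1}$. By convexity, it minimizes $tM'-\psi_l(t)$ over all $t\ge\theta_l$. Lemma 4(iii) then gives $\eta_l(\pi_l(M'))\le M'$. The definition of $\psi_l(t)$ gives $\eta_l(\pi_l(M')+\varepsilon)\ge M'+\varepsilon/t$ for all $\varepsilon\ge0$. The pair is therefore critical. ∎

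## D. Proof of Proposition 2

We use induction on $k$. For $k=1$, the set $G$ is a half-line with conditional mean $\eta_1(p)$, and the claim is immediate.

Let $k\ge2$. Since $G_k(p,M+\varepsilon)\downarrow G_k(p,M)$ as $\varepsilon\downarrow0$, we may assume $\eta_k(p)<M$. Write $g=|z|-M$ and $d\nu=e^{-|z|}dz$.

Within the orthant, $G$ is defined by $\theta\cdot z\ge p$ and by the inequalities
$$\sum_{j\le k}(\theta_j-t)^+z_j\ge p-tM+\psi_l(t),\qquad1\le l<k,\quad\theta_l\le t\le\theta_{l+1}. \tag{5}$$
The coefficients are non-negative and non-decreasing in $j$. So $G$ is a closed convex up-set, and it is preserved by moving any part of $z_i$ into $z_k$.

**Step 1: $G$ contains an up-set $A$ with $\mu_M(A)<0$.** The set $H_k(p)$ contains such an up-set. For each $l=1,\dots,k-1$, delete from it the points where $V_l>V_k$. By (5), an up-set remains.

The deleted condition depends only on $y$ and reads $p'>\pi_l(M')$. By Lemma 4(iii), it implies $\eta_l(p')>M'$. Each deleted section is an up-set in $H_l(p')$, so it has non-negative $\mu_{M'}$-measure. What remains therefore still has negative measure.

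Since $G\setminus A$ is a down-set of $G$, the second claim of the proposition will follow from the first.

**Step 2: a local inequality.** Write $z=(z',z_k)$. Since $G$ is non-empty, it contains a point on the last axis. So
$$s_0(z')=\min\{s\ge0:(z',s)\in G\}$$
is finite and convex. Let $r(z)=z_k-s_0(z')$ be the height above this floor. We claim that
$$\int_D(g-r)\,d\nu\le0\quad\text{for every down-set } D\text{ of }G. \tag{6}$$
We split the floor into pieces to which the induction hypothesis applies.

*Points with $s_0=0$.* If there are any, they form $G_{k-1}(p,M)$ by (S), and
$$p\le tM-\psi_{k-1}(t)\quad\text{for } t\in[\theta_{k-1},\theta_k].$$
Some section $z_k=s\ge0$ of the set $A$ from Step 1 has negative measure, so $\eta_{k-1}(p-\theta_ks)\le M-s$. By Lemma 4(iii), the displayed inequality then holds for $t\ge\theta_k$ as well. Hence $\eta_{k-1}(p)\le M$.

*Points with $s_0>0$.* At such a floor point, $V_l=V_k$ for some $l<k$. Take the largest such $l$. If $l=0$, then $V_1<0$, so $g<0$ at that point by Lemma 5(i).

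If $l\ge1$, write the point as $(\zeta,y)$. By Lemma 5(ii), $\eta_l(p')=M'$, and one of the inequalities (5) for this $l$ binds with $t<\theta_{l+1}\le\theta_k$. That inequality does not involve $\zeta$ and has a positive coefficient on $z_k$. So $z_k$ is the least value at which $V_k\ge V_l$, given $z_{l+1},\dots,z_{k-1}$. By (S), the floor points of index $l$ that share these coordinates form exactly $G_l(p',M')\times\{y\}$.

Now fix a height $\rho\ge0$. The floor points $\hat z$ with $\hat z+\rho e_k\in D$ form a down-set within each piece. Summing over the pieces, using the induction hypothesis and Fubini's theorem,
$$\int\mathbf 1_D\big(z',s_0(z')+\rho\big)\,\big(|z'|+s_0(z')-M\big)\,e^{-|z'|-s_0(z')}\,dz'\le0 .$$
Multiplying by $e^{-\rho}$ and integrating over $\rho$ gives (6).

**Step 3: transfers toward the last good.** Let $h$ be the ironing of $g$ on $\Omega=\operatorname{int}G$. It is convex by Proposition 1. By Step 1 and (3), the convex up-set $A_0=\{h\le0\}$ is non-null. We claim that its closure contains a point $Te_k$.

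Fix $i<k$, and partition the orthant into segments parallel to $e_k-e_i$. Let $L(z)$ be the length, measured in $z_i$, of the intersection of $A_0$ with the segment through $z$. Slide each intersection to the end of its segment, which produces
$$A'=\{z:z_i<L(z)\}.$$
This set lies in $G$. It is an up-set, because $L$ is non-decreasing and, when $L(z)>0$,
$$L(z+se_i)=L(z+se_k)\ge L(z)+s .$$

Since $|z|$ is constant on each segment, $A'$ and $A_0$ have the same $\nu$-measure and the same $\mu_M$-measure. By (3),
$$\int_{A'}h\,d\nu\le\mu_M(A')=\mu_M(A_0)=\int_{A_0}h\,d\nu .$$
As $h>0$ outside $A_0$, the two sets agree almost everywhere. The closure of the convex set $A_0$ is therefore preserved by moving $z_i$ into $z_k$. Applying this for each $i<k$ proves the claim.

**Step 4: from local to global.** Let $z\in\Omega$ and $0<s<1$. The point $z+sTe_k$ is a convex combination of $z/(1-s)\in\Omega$ and $Te_k$. Approximating $Te_k$ from within $A_0$, and using that $h$ is convex, continuous and non-increasing, we get
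$$h(z+sTe_k)\le(1-s)h(z).$$
Letting $s\to1$ shows that $h\le0$ on $\{r>T\}$. With $h^*=\sup h$, we also have $h\le(1-s)h^*$ on $\{r>sT\}$.

For any $\lambda$, the set $D_\lambda=\{h>\lambda\}$ is an open down-set. By (6) and the equality case of (3),
$$\int_{D_\lambda}(h-r)\,d\nu\le0 .$$
Hence $D_\lambda$ must be empty whenever it is contained in $\{r\le\lambda\}$.

Taking $\lambda=T$ gives $h^*\le T$. Suppose $h^*>0$, and choose $s$ so small that $\lambda=(1-s)h^*\ge sT$. Then $D_\lambda$ is non-empty and contained in $\{r\le sT\}\subseteq\{r\le\lambda\}$, a contradiction.

Therefore $h\le0$, and (3) gives $\mu_M(D)\le\int_Dh\,d\nu\le0$ for every down-set $D$ of $G$. ∎
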